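# Propagation of chaos for chaotic McKean–Vlasov semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Long time estimates for mean field particle systems usually rest on the stability of the limiting McKean–Vlasov semigroup. This article treats semigroups with positive Lyapunov exponents, for which these estimates become void after a time of order $\log N$. We show that stability can be replaced by the Sinai–Ruelle–Bowen (SRB) property.

Consider any smooth interaction on the torus and any SRB measure of its semigroup. The $N$-particle system started from the corresponding mixture of product measures follows a single solution of the McKean–Vlasov equation, distributed according to that measure. The precision is $N^{-1/2+\epsilon}$ and the horizon is any multiple of $\log N$. No uniform hyperbolicity is needed. Conversely, this property fails for every ergodic measure that violates Pesin's entropy formula.

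On attractors with a dominated splitting, we also prove an entropy selection principle for the stationary particle system. It gives particle systems whose stationary laws converge to the de Finetti mixture directed by the SRB measure of a hyperbolic or Lorenz attractor.

## 1 Introduction

### 1.1 Description of the models

Let $\mathcal P$ be the set of probability measures on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. We consider drift functions
$$b_t(x,\mu)=B_t\Big(x,\int V_t(x,y)\,\mu(dy)\Big),$$
where $B$ and $V$ are vector valued, smooth in all variables and $1$-periodic in $t$. This class contains all smooth autonomous pair interactions. The McKean–Vlasov diffusion is
$$dX_t=b_t(X_t,\mu_t)\,dt+dW_t,\qquad \mu_t=\mathrm{Law}(X_t).$$
We write $\mu_t=\phi_{\tau,t}(\mu_\tau)$ for its evolution semigroup and $f:=\phi_{0,1}$ for the period map. The mean field particle system is
$$d\xi^i_t=b_t(\xi^i_t,m_t)\,dt+dW^i_t,\qquad m_t:=\frac1N\sum_{i\le N}\delta_{\xi^i_t},\tag{1.1}$$
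with independent Brownian motions $W^i$.

Arnaudon and Del Moral [1] compare $m_t$ with its limit by expanding $\tau\mapsto\phi_{\tau,t}(m_\tau)$ to second order. When the differentials $D\phi$ and $D^2\phi$ decay exponentially, this gives errors that are uniform in time. Their result belongs to a wider program: to deduce the long time behavior of the particles from that of the nonlinear semigroup.

A McKean–Vlasov semigroup can, however, be a chaotic dynamical system. Its differentials then grow exponentially, and sampling errors of size $N^{-1/2}$ become macroscopic in a time of order $\log N$. Two questions arise. Does the McKean–Vlasov equation still describe the particles after that time? And which of its many invariant measures does the particle system select?

### 1.2 Statement of some main results

We say that a law $\varrho$ on $\mathcal P$ has property **(PC)** when the following holds. Draw $\mu$ from $\varrho$, and then draw the $\xi_0^i$ independently from $\mu$. For all $K,\epsilon>0$, the particle system can be coupled with a variable $Y$ of law $\varrho$ so that
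$$\mathbb P\Big(\sup_{t\le K\log N}\|m_t-\phi_{0,t}(Y)\|\le N^{-1/2+\epsilon}\Big)\longrightarrow1.\tag{1.2}$$
The norm is a negative Sobolev norm.

For every ergodic invariant measure $\nu$ of $f$, with no further assumption on the drift, we prove
$$\nu\text{ is SRB}\ \Longrightarrow\ \nu\text{ has (PC)}\ \Longrightarrow\ h(\nu)=\lambda^+(\nu).\tag{1.3}$$
Here $h$ is the Kolmogorov–Sinai entropy and $\lambda^+$ is the sum of the positive Lyapunov exponents. The three properties are equivalent when no exponent vanishes.

For an equilibrium, the entropy formula says that there is no positive exponent. Thus (1.3) extends the linear stability criterion to arbitrary recurrent dynamics. When $\lambda^+>0$, the variable $Y$ cannot be $\mu$ itself, because the future noise determines which orbit is followed.

Our second result concerns the stationary regime. For a class of attractors, described in section 2.3, it leads to limits of the form
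$$\lim_{N\to\infty}\ \lim_{t\to\infty}\ \mathrm{Law}(\xi^1_t,\dots,\xi^q_t)=\int\mu^{\otimes q}\ \nu_{\rm SRB}(d\mu).\tag{1.4}$$

The proof of (1.2) modifies the backward interpolation of [1]. We average the semigroup across its unstable directions against a Gaussian kernel. The covariance of this kernel is that of all future fluctuations, transported backward in time. The averaged semigroup is smooth at scale $N^{-1/2}$, up to small powers of $N$, and the second order term of the expansion is compensated by the evolution of the covariance.

Section 2 states the theorems and discusses earlier work. Section 3 collects estimates on the semigroup and on local fluctuations. Section 4 develops the Gaussian interpolation. Section 5 proves the entropy bounds. The appendix contains an accessibility argument and the construction of the examples.

### 1.3 Some basic notation

Fix an integer $s>d/2+3$. Let $(H,\|\cdot\|)$ be the Hilbert space of elements of $H^{-s}(\mathbb T^d)$ with zero mass. Subtracting the uniform measure identifies $\mathcal P$ with a compact convex subset of $H$. The dual of $H$ is $H^s$ modulo constants, and $\|\varphi\|_j$ denotes the $H^j$ norm modulo constants. Determinants refer to the Euclidean structures induced by $H$.

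We set $\sigma:=N^{-1/2}$. The letter $C$ denotes constants that may change from line to line and never depend on $N$ or on a time horizon.

## 2 Statement of the main theorems

### 2.1 Regular orbits and SRB measures

The map $f$ is injective, and its differentials are compact and injective (section 3.1). For $y\in\mathcal P$ and a subspace $E\subset H$ of finite dimension, set
$$y_k:=f^k(y),\qquad S_{j,k}:=Df^{k-j}(y_j),\qquad E_k:=S_{0,k}E.$$
Let $A_{j,k}:E_j\to E_k$ be the restriction of $S_{j,k}$, and let $J_k:=|\det A_{0,k}|$.

**Definition 2.1.** The pair $(y,E)$ is *regular* with rate $\lambda>0$ if there are projections $\pi_k$ onto $E_k$, satisfying $\pi_kS_{j,k}=S_{j,k}\pi_j$, such that for every $\epsilon>0$
$$\sup_{0\le j\le k}e^{-\epsilon k}\Big(\|\pi_k\|+e^{\lambda(k-j)}\|A_{j,k}^{-1}\|+\|S_{j,k}(1-\pi_j)\|\Big)<\infty.\tag{2.1}$$
A law on $\mathcal P$ is *admissible* if it is a mixture of laws $\varrho_D$ of the following kind. Each $\varrho_D$ is absolutely continuous with respect to the volume of a compact embedded $C^1$ disc $D\subset\mathcal P$, and $(y,T_yD)$ is regular for $\varrho_D$-almost every $y$. Points count as discs of dimension zero.

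Let $\nu$ be an ergodic invariant measure of $f$. It is carried by $\mathcal A:=\bigcap_kf^k(\mathcal P)$. The multiplicative ergodic theorem for compact injective cocycles [2, 3] gives a finite number $u$ of positive exponents, counted with multiplicity. It also gives a measurable invariant bundle $E^u$ of dimension $u$ such that, almost surely, $(y,E^u(y))$ is regular and $k^{-1}\log J_k\to\lambda^+$. Ruelle's inequality $h(\nu)\le\lambda^+$ holds in this setting [4].

The measure $\nu$ is called *SRB* if its conditional measures on unstable manifolds are absolutely continuous. By convention this includes the case $u=0$.

Unstable manifolds are $C^1$ and tangent to $E^u$. They lie in $\mathcal P$: their backward orbits approach $\mathcal A$ in smooth norms, and $\mathcal A$ consists of uniformly positive densities. Hence every SRB measure is admissible.

### 2.2 Propagation of chaos beyond the Lyapunov time

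**Theorem 2.2.** *Every admissible law has property (PC).*

By exchangeability, it follows that for every $K$, every $q$ and every continuous function $F$,
$$\sup_{t\le K\log N}\Big|\mathbb E F(\xi^1_t,\dots,\xi^q_t)-\int\phi_{0,t}(y)^{\otimes q}(F)\,\varrho(dy)\Big|\longrightarrow0.$$

The next theorem is the converse.

**Theorem 2.3.** *Let $\nu$ be ergodic with $h(\nu)<\lambda^+$. Let $\beta>0$ and*
$$K>\frac{u}{2(\lambda^+-h(\nu))}.$$
*For any initial laws of the particles and any couplings with a variable $Y$ of law $\nu$,*
$$\mathbb P\Big(\max_{k\le K\log N}\|m_k-f^k(Y)\|\le N^{-\beta}\Big)\longrightarrow0.$$

For an equilibrium with one unstable direction, the threshold is the familiar escape time $\log N/(2\lambda^+)$.

Theorems 2.2 and 2.3, together with Ruelle's inequality, prove (1.3). To close the loop we use a theorem of Blumenthal and Young [5]. Consider an injective $C^2$ map of a Banach space with injective compact differentials, and an ergodic measure carried by a compact invariant set of finite box dimension. If there is a positive exponent and no zero exponent, the entropy formula implies the SRB property. The structural hypotheses are checked in section 3.1.

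**Corollary 2.4.** *For an ergodic measure without zero exponent, the SRB property, property (PC) and Pesin's formula are equivalent.*

### 2.3 Long time averages and invariant measures

A compact set $\Lambda=f(\Lambda)$ is an *attractor* if $\Lambda=\bigcap_kf^k(U)$ for some open set $U\subset\mathcal P$ with $f(\overline U)\subset U$. Its basin is $\bigcup_kf^{-k}(U)$.

A *dominated splitting* on $\Lambda$ is a norm continuous family of projections $(\pi_z)_{z\in\Lambda}$ of rank $u\ge1$, with ranges $E_z$. We require $\pi_{f(z)}Df(z)=Df(z)\pi_z$ and, for some $\lambda>0$,
$$\|(Df^T(z)|_{E_z})^{-1}\|\ \|Df^T(z)(1-\pi_z)\|\le Ce^{-\lambda T}.$$
Let $\mathcal M(\Lambda)$ be the set of invariant probability measures $\nu$ on $\Lambda$ such that
$$h(\nu)\ge\int\log\big|\det Df(z)|_{E_z}\big|\ \nu(dz).\tag{2.2}$$
If $E$ carries exactly the positive exponents, (2.2) is Pesin's formula.

By ellipticity, the chain $(\xi_k)_{k\in\mathbb N}$ has a unique invariant law. Let $\nu_N$ be the corresponding law of the empirical measure.

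**Theorem 2.5.** *Let $\Lambda$ be an attractor with a dominated splitting.*

*(i) Assume that $m_0$ belongs to a fixed compact subset of the basin with probability tending to one. Let $n=n_N$ satisfy $n/\log N\to\infty$ and $(\log n)/N\to0$. Then every limit point of $n^{-1}\sum_{k<n}\mathrm{Law}(m_k)$ belongs to $\mathcal M(\Lambda)$.*

*(ii) Assume that the closure of every forward orbit meets the closure of the basin. Then every limit point of $(\nu_N)$ belongs to $\mathcal M(\Lambda)$.*

For an autonomous drift, the limit points in (ii) are invariant under the whole semiflow. If $\mathcal M(\Lambda)$ contains only one such measure, then $\nu_N$ converges to it, and exchangeability gives (1.4).

### 2.4 Illustrations

**Theorem 2.6.** *Let $\Lambda_0$ be a transitive hyperbolic attractor of a smooth vector field on $\mathbb R^p$, with nontrivial unstable bundle, or a geometric Lorenz attractor. There is an autonomous drift on the circle with the following properties.*

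*Its semigroup has an attractor that is affinely conjugate to $\Lambda_0$, up to a constant time change. Moreover, (1.4) holds, where $\nu_{\rm SRB}$ is the image of the SRB measure of $\Lambda_0$.*

These attractors carry infinitely many periodic orbits and uncountably many ergodic measures. The particle system selects exactly one of these measures.

### 2.5 Comments on the conditions

Theorems 2.2 and 2.3 need no smallness, convexity or uniform hyperbolicity. Zero exponents are allowed, so both apply to autonomous drifts. An ergodic measure of a semiflow is ergodic for all but countably many time steps, and the value of the period plays no role in the proofs.

Three limitations should be noted.

- In the presence of zero exponents we prove (1.3), but not that the entropy formula implies the SRB property. This last implication is known in finite dimension [6].
- Without a dominated splitting we make no claim about the stationary regime.
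- The drifts of theorem 2.6 depend nonlinearly on finitely many moments. They are not pair interactions.

### 2.6 Comparisons with existing literature

The time-uniform estimates of [1] assume contraction. Later work obtained sharp rates [7, 8], replaced contraction by global attraction and linear stability [9], and related these estimates to logarithmic Sobolev inequalities [10, 11]. Beyond the case of a single equilibrium, there are results on circles of equilibria [9], stable periodic orbits [12], and thresholds for diffusions on the circle [13].

For general dynamics, it is classical that limits of stationary laws are invariant measures of the limiting flow; see [14] for this principle. Chaotic mean field limits are discussed numerically and heuristically in [15]. We know of no earlier theorem that establishes propagation of chaos past the Lyapunov time for such limits, or that identifies their stationary measure.

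The closest antecedents of theorem 2.5 are finite dimensional. They are the stochastic stability theorems of Kifer [16] and Young [17], and the zero-noise limits of Cowieson and Young [18]. Those works use transition densities or random diffeomorphisms. Here the phase space has infinite dimension and the empirical measure is confined to a singular subset of it, so we work only with a central limit estimate.

The comparison with a linear Gaussian chain along an orbit goes back to Kifer. We know of no counterpart of theorem 2.2 for arbitrary SRB measures, even in finite dimension.

Several other ideas are borrowed. The deterministic form of (2.2) appears in [19]. Section 5 uses Hadamard's graph transform, Mañé's partitions [20] and Misiurewicz's entropy argument [21]. The quantity $\lambda^+-h$ is the escape rate of Kantz and Grassberger [22]. The appendix uses a Freidlin–Wentzell comparison and a realization of vector fields in the spirit of Poláčik [23].

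## 3 Some preliminary results

### 3.1 Differentials of the semigroup

The map $\mu\mapsto\mathrm{div}(\mu\, b_t(\cdot,\mu))$ is smooth from $H^{-s}$ to $H^{-s-1}$, with derivatives bounded on $\mathcal P$. The heat semigroup gains one derivative at the cost $t^{-1/2}$. Duhamel's formula and Gronwall's lemma therefore give, for $T\ge1$, $0<t-\tau\le T$ and $\mu,\mu'\in\mathcal P$,
$$\begin{gathered}\|D\phi_{\tau,t}(\mu)\|\le C^T,\qquad\|D\phi_{\tau,t}(\mu)-D\phi_{\tau,t}(\mu')\|\le C^T\|\mu-\mu'\|,\\ \|D\phi_{\tau,t}(\mu)^*\varphi\|_{s+1}\le C^T(t-\tau)^{-1/2}\|\varphi\|_s.\end{gathered}\tag{3.1}$$
The adjoint $D\phi_{\tau,t}(\mu)^*$ is the first order operator $D_\mu\phi_{\tau,t}$ of [1]. The same argument extends $f$ smoothly to a neighborhood of $\mathcal P$.

For $1/2\le t-\tau\le2$, the measure $\phi_{\tau,t}(\mu)$ has a smooth density bounded below by a positive constant. This density is a Lipschitz function of $\mu$ in every $C^k$ norm, and $Df$ is smoothing, hence compact. Backward uniqueness for parabolic equations shows that $f$ and $Df$ are injective.

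By smoothing, the image under $f$ of a ball of radius $a$ is covered by a bounded number of balls of radius $a/2$. Since $f(\mathcal A)=\mathcal A$, the set $\mathcal A$ is covered by $C^{j+1}$ balls of radius $2^{-j}$. It therefore has finite box dimension.

### 3.2 Local fluctuations

For $z\in\mathcal P$ and an integer $T\ge1$, define covariance forms on test functions by
$$Q_T(z)[\varphi]:=\int_0^T\phi_{0,\tau}(z)\big(|\nabla\varphi_\tau|^2\big)\,d\tau,\qquad\varphi_\tau:=D\phi_{\tau,T}(\phi_{0,\tau}(z))^*\varphi.$$
We also set $Q_0(z)[\varphi]:=z(\varphi^2)-z(\varphi)^2$.

**Lemma 3.1.** *Start (1.1) from a deterministic configuration, and set $\zeta:=(m_T-f^T(m_0))/\sigma$.*

*(a) For all $x>0$,*
$$\mathbb P\Big(\sup_{t\le T}\|m_t-\phi_{0,t}(m_0)\|\ge\sigma x\Big)\le C\exp(-x^2/C^T).$$

*(b) Let $p:H\to\mathbb R^u$ be a bounded linear map, let $z\in\mathcal P$, and let $G$ be a centered Gaussian vector with covariance $pQ_T(z)p^*$. Then*
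$$|\mathbb EF(p\zeta)-\mathbb EF(G)|\le C^T(1+\|p\|)^3\,\|F\|_{C^3}\,(\sigma+\|m_0-z\|).$$

*If the initial particles are sampled independently from $\mu$, the same two bounds hold for $\zeta=(m_0-\mu)/\sigma$. In this case $C^T$, $Q_T$ and $\|m_0-z\|$ are replaced by $C$, $Q_0$ and $\|\mu-z\|$.*

*Proof.* By Itô's formula, $m_t$ solves the McKean–Vlasov equation with an additional term $\sigma\,dM_t$, where
$$\partial_t\langle M(\varphi)\rangle_t=m_t(|\nabla\varphi|^2).$$
Since $s-2>d/2+1$, $M$ is a martingale in $H^{-s+2}$ whose bracket has trace at most $Ct$. Its running maximum thus has Gaussian tails [24]. An integration by parts bounds its convolution with the heat semigroup, in $H$, by $CT\sup_t\|M_t\|_{H^{-s+2}}$. Gronwall's lemma gives (a).

Now linearize along $\phi_{0,\tau}(m_0)$. By (a) and (3.1),
$$\zeta(\varphi)=\int_0^TdM_\tau(\varphi_\tau)+R(\varphi),\qquad\mathbb E\|R\|\le C^T\sigma.$$
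We have $\||\nabla\varphi_\tau|^2\|_s\le C\|\varphi_\tau\|_s\|\varphi_\tau\|_{s+1}$, which is integrable in $\tau$ by (3.1). Hence the bracket density of the stochastic integral differs from the integrand of $Q_T(m_0)[\varphi]$ by at most $C^T\sigma\|\varphi\|_s^2$ in $L^1(d\tau\otimes\mathbb P)$. The same estimates show that $Q_T$ is Lipschitz with constant $C^T$.

Convolve $F$ with the Gaussian law whose covariance is the part of $pQ_T(m_0)p^*$ accumulated on $[\tau,T]$. Itô's formula for this function along the stochastic integral proves (b) for $z=m_0$. The Lipschitz bound on $Q_T$ gives the general case.

For the initial sampling, use Hoeffding's inequality in Hilbert space [24] and Lindeberg's replacement argument. ∎

### 3.3 Nondegeneracy

**Lemma 3.2.** *Let $\pi_1,\pi_2$ be projections of finite rank with $\pi_2Df(y)=Df(y)\pi_1$. Assume that the restriction $A$ of $Df(y)$ maps the range of $\pi_1$ onto that of $\pi_2$. If $\|\pi_2\|\le L$ and $\|A^{-1}\|\le L$, with $L\ge2$, then for every $z\in\mathcal P$*
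$$\pi_1Q_1(z)\pi_1^*\ge L^{-C}I\quad\text{on the range of }\pi_1.$$

*Proof.* Let $\varphi$ be the composition of $\pi_1$ with a unit linear form on its range. Then $\|\varphi\|_s\ge1$. The identity $\pi_1=A^{-1}\pi_2Df(y)$ and (3.1) give $\|\varphi\|_{s+1}\le CL^2$. By interpolation, $\|\varphi\|_1\ge L^{-C}$.

The backward equation gives $\|\varphi_\tau-\varphi\|_1\le CL^2(1-\tau)$. Thus $\|\varphi_\tau\|_1\ge\|\varphi\|_1/2$ on an interval of length $L^{-C}$ ending at time $1$. On this interval, $\phi_{0,\tau}(z)$ has a density bounded below. ∎

## 4 Gaussian interpolation

This section proves theorem 2.2.

### 4.1 Reduction and choice of parameters

Fix $K$ and $\epsilon$. Let $\delta_N(\varrho)$ be the least probability, over all couplings, that the event in (1.2) fails. By Strassen's theorem [25],
$$\delta_N(\varrho)=\sup_{\mathcal B\text{ closed}}\Big[\varrho(\mathcal B)-\mathbb P\big(\text{the inequality in (1.2) holds for some }Y\in\mathcal B\big)\Big].$$
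This function of $\varrho$ is Borel, convex, and Lipschitz in total variation. By dominated convergence, it suffices to treat one disc $D$, of dimension $u$. We write $dy$ for its volume.

Let $\mathcal R_\lambda$ be the set of interior points $y$ such that $(y,T_yD)$ is regular with rate $\lambda$. The projections in (2.1) are measurable functions of $y$. Indeed,
$$\pi_j=\lim_kA_{j,k}^{-1}P_kS_{j,k},$$
where $P_k$ is the orthogonal projection onto $E_k$.

We shall prove that, for every $\lambda>0$ and every continuous probability density $\rho$ on $D$,
$$\limsup_N\delta_N(\rho\,dy)\le\int_{D\setminus\mathcal R_\lambda}\rho\,dy.\tag{4.1}$$
The theorem follows by approximating the density of $\varrho_D$ in $L^1$ and letting $\lambda\to0$.

Set
$$n:=\lceil K\log N\rceil,\qquad L:=N^\theta,\qquad r:=\sigma L^9.$$
Exponents $C$ in expressions $L^C$ depend only on the drift, $s$ and $u$. We choose $\theta<\min(\lambda K/8,\epsilon/10)$ so small that all the expressions $L^C\sigma$ below are negative powers of $N$. We take $N$ large throughout.

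Let $\mathcal G_N$ be the set of $y\in\mathcal R_\lambda$ with the following two properties.

- The sum in parentheses in (2.1) is at most $L$ for all $j\le k\le n+1$.
- Every secant or tangent vector $v$ of $D\cap B(y,2r)$ satisfies $\|(1-\pi_0)v\|\le\|\pi_0v\|$.

Every point of $\mathcal R_\lambda$ belongs to $\mathcal G_N$ for all large $N$.

### 4.2 An approximate martingale

We treat the initial sampling as one more step. Set $m_{-1}:=\mu$ and $\zeta_0:=(m_0-\mu)/\sigma$. For $k\ge0$, set $\zeta_{k+1}:=(m_{k+1}-f(m_k))/\sigma$. Let $(\mathcal F_k)_{k\ge-1}$ be the natural filtration.

Fix $y\in\mathcal G_N$. For $k\ge0$, put $A_k:=A_{k,k+1}$ and $q_k:=\pi_{k+1}Q_1(y_k)\pi_{k+1}^*$. For $k=-1$, put
$$y_{-1}:=y,\quad\pi_{-1}:=\pi_0,\quad A_{-1}:=I,\quad J_{-1}:=1,\quad q_{-1}:=\pi_0Q_0(y)\pi_0^*.$$
Define covariances on the spaces $E_k$, with $E_{-1}:=E_0$, by the backward recursion
$$\Sigma_n:=L^{14}I,\qquad\Sigma_k:=A_k^{-1}(\Sigma_{k+1}+q_k)(A_k^{-1})^*.$$
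Let $g_k$ be the centered Gaussian density with covariance $\Sigma_k$. If $G_k$ is centered Gaussian with covariance $q_k$, then
$$|\det A_k|\ \mathbb E\,g_{k+1}(A_kw+G_k)=g_k(w).\tag{4.2}$$

Unfolding the recursion gives $\|\Sigma_k\|\le L^{16}e^{-2\lambda(n-k)}+CnL^4$ for $k\ge0$. Together with lemma 3.2, this yields
$$L^{-C}I\le\Sigma_k\le2L^{16}I,\qquad\Sigma_{-1}\le L^5I,\qquad\|g_k\|_{C^3}\le L^C.\tag{4.3}$$

Set $e_k:=m_k-y_k$ and $w_k:=\pi_ke_k/\sigma$. Let $I_k(y)$ be the indicator of the event
$$\|e_{-1}\|\le\sigma L^3,\qquad\|\zeta_j\|\le L\ \text{ and }\ \|w_j\|\le L^9/2\quad\text{for }0\le j\le k.$$
For $j\ge0$ we have
$$e_{j+1}=Df(y_j)e_j+\sigma\zeta_{j+1}+O(\|e_j\|^2).\tag{4.4}$$
We claim that $I_k=1$ implies
$$\|(1-\pi_j)e_j\|\le\sigma L^5\quad\text{and}\quad\|e_j\|\le r\qquad(j\le k).\tag{4.5}$$
Indeed, suppose (4.5) holds before step $j$. Projecting (4.4) and summing gives
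$$\|(1-\pi_j)e_j\|\le2\sigma L^4+nL(\sigma L+Cr^2)\le\sigma L^5.$$
The bound on $w_j$ then gives $\|e_j\|\le r$.

The interpolating process is
$$Z_k(y):=\sigma^{-u}J_k(y)\,g_k(w_k)\,I_k(y).$$

**Lemma 4.1.** *For $-1\le k<n$,*
$$\big|\mathbb E(Z_{k+1}(y)\mid\mathcal F_k)-Z_k(y)\big|\le L^C\sigma^{1-u}J_k(y)I_k(y).$$

*Proof.* Work on the event $I_k=1$. By (4.4) and (4.5),
$$w_{k+1}=A_kw_k+\pi_{k+1}\zeta_{k+1}+O(Lr^2/\sigma).$$
By lemma 3.1(a) and (4.3), removing the two new constraints from $I_{k+1}$ changes the conditional mean of $g_{k+1}(w_{k+1})I_{k+1}$ by at most $L^Ce^{-L^2/C}$. Removing the remainder $O(Lr^2/\sigma)$ costs $L^C\sigma$.

Lemma 3.1(b), with $z=y_k$, replaces $\pi_{k+1}\zeta_{k+1}$ by $G_k$ at the cost $L^C\sigma$. We conclude with (4.2) and $J_{k+1}\le CJ_k$. ∎

### 4.3 Volume estimates

The Jacobian in lemma 4.1 is large. It is compensated by the small volume of the random set
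$$D_k:=\{y\in\mathcal G_N:\ I_k(y)=1\}.$$

**Lemma 4.2.** *Uniformly over realizations and over $-1\le k\le n$,*
$$\int_{D_k}J_k(y)\,dy\le L^C\sigma^u\qquad\text{and}\qquad\int_{D_n}Z_n(y)\,dy\le1+o(1).$$

*Proof.* The case $k=-1$ is immediate. Let $k\ge0$, assume $D_k\ne\emptyset$, and fix $y\in D_k$. All the projections below are those of $y$.

Let $v_j$ be either the difference of the orbits of two points of $D_k$, or the image under $Df^j$ of a tangent vector of $D$ at a point of $D_k$. By (3.1) and (4.5),
$$v_{j+1}=(Df(y_j)+R_j)v_j,\qquad\|R_j\|\le Cr.$$
Also $\|(1-\pi_0)v_0\|\le\|\pi_0v_0\|$, by the definition of $\mathcal G_N$.

Put $M:=\max_{j\le k}\|v_j\|$. Solve the recursion backward for $\pi_jv_j$ and forward for $(1-\pi_j)v_j$. This gives
$$\|\pi_jv_j\|\le Le^{-\lambda(k-j)}\|\pi_kv_k\|+CnL^2rM,$$
$$\|(1-\pi_j)v_j\|\le L\|\pi_0v_0\|+CnLrM\le L^2e^{-\lambda k}\|\pi_kv_k\|+CnL^3rM.$$
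Since $nL^3r\to0$, we obtain
$$M\le4L^2\|\pi_kv_k\|,\qquad\|(1-\pi_k)v_k\|\le\kappa_k\|\pi_kv_k\|,\qquad\kappa_k:=L^2e^{-\lambda k}+CnL^5r.\tag{4.6}$$

Consider the $C^1$ map $\Psi(y'):=\pi_k(f^k(y')-m_k)$ from $D$ to $E_k$. By (4.6) it is injective on $D_k$, and its Jacobian there is at least $(1+\kappa_k)^{-u}J_k(y')$. For every $\chi\ge0$, the change of variables formula gives
$$\int_{D_k}J_k(y')\,\chi(\Psi(y'))\,dy'\le(1+\kappa_k)^u\int_{E_k}\chi.\tag{4.7}$$
Since $\|\Psi\|\le Lr$ on $D_k$, the first assertion follows.

Now take $k=n$, so that $\kappa_n\to0$. For $y'\in D_n$, (4.5) shows that $m_n-f^n(y')$ lies within $\sigma L^5$ of $\sigma w_n(y')$. The latter vector is tangent to $f^n(D)$ at $f^n(y')$. Therefore (4.6) gives
$$\|w_n(y')\|\ge(1-\kappa_n)\big(\|\Psi(y')\|/\sigma-L^6\big)_+.$$
The density $g_n$ is isotropic, with standard deviation $L^7\gg L^6$. Inserting the last bound in (4.7) proves the second assertion. ∎

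### 4.4 End of the proof

For $y\in\mathcal R_\lambda$ and $N$ large,
$$\mathbb EZ_{-1}(y)=\int_D\rho(\mu)\,\sigma^{-u}g_{-1}\big(\pi_0(\mu-y)/\sigma\big)\,1_{\|\mu-y\|\le\sigma L^3}\,d\mu.$$
Near $y$, the map $\mu\mapsto\pi_0(\mu-y)$ is a chart of $D$ whose differential at $y$ is the identity. Since $\Sigma_{-1}\le L^5I$ and $\sigma L^3\to0$, we get $\mathbb EZ_{-1}(y)\to\rho(y)$.

Dominated convergence, applied to $(\rho-1_{\mathcal G_N}\mathbb EZ_{-1})_+$, gives uniformly over closed sets $\mathcal B$
$$\int_{\mathcal B\cap D}\rho\,dy\le\int_{\mathcal B\cap\mathcal G_N}\mathbb EZ_{-1}\,dy+\int_{D\setminus\mathcal R_\lambda}\rho\,dy+o(1).$$
Lemmas 4.1 and 4.2 then give
$$\begin{aligned}\int_{\mathcal B\cap\mathcal G_N}\mathbb EZ_{-1}\,dy&\le\mathbb E\int_{\mathcal B\cap\mathcal G_N}Z_n\,dy+(n+1)L^C\sigma\\&\le\mathbb P\Big(\exists y\in\mathcal B:\ \max_{0\le k\le n}\|m_k-y_k\|\le r\Big)+o(1).\end{aligned}$$

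It remains to treat noninteger times. By lemma 3.1(a), outside an event of probability $Cne^{-L^2/C}$, we have $\|m_t-\phi_{k,t}(m_k)\|\le\sigma L$ for all $k\le n$ and $t\in[k,k+1]$. By (3.1), the distance to the orbit of $y$ is then at most $Cr\le N^{-1/2+\epsilon}$ at all times up to $n$.

This proves (4.1), and with it theorem 2.2. ∎

## 5 Entropy estimates

### 5.1 The probability of a tube

Fix $u\ge1$ and $C_0\ge2$. A *block* consists of a point $z\in\mathcal P$, an integer $T\ge1$, and projections $\pi,\pi'$ of rank $u$ and norm at most $C_0$. With $S:=Df^T(z)$, we require $\pi'S=S\pi$. We also require that the restriction $A$ of $S$ to the range of $\pi$ satisfies
$$\|A^{-1}\|\le C_0^T,\qquad\|A^{-1}\|\,\|S(1-\pi)\|\le\tfrac14,\qquad\Sigma:=A^{-1}\pi'Q_T(z)\pi'^*(A^{-1})^*\ge I/C_0.\tag{5.1}$$

For an invariant family of projections along the orbit of $z$, the matrix $\Sigma$ is nondecreasing in $T$, because $Q_T$ is additive in time. The last condition then only needs to be checked at $T=1$.

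**Proposition 5.1.** *There is a constant $C_1\ge1$, depending only on the drift, $s$, $u$ and $C_0$, with the following property. For every $T_1$ there are $c\in(0,1)$ and $N_0$ such that the statement below holds.*

*Let $(z_i,T_i,\pi_i,\pi'_i)_{0\le i<q}$ be blocks with $\|\pi'_i-\pi_{i+1}\|\le c^{T_i}$ for $i<q-1$. Let $t_0\in\mathbb N$ and $t_{i+1}:=t_i+T_i$. For $N\ge N_0$ and any initial law,*
$$\mathbb P\big(\|m_{t_i}-z_i\|\le c^{T_i}\text{ for all }i<q\big)\le C_1N^{u/2}\prod_{i<q}\frac{C_1^{\,1+T_i1_{T_i>T_1}}}{|\det A_i|}.$$

*Proof.* Let $\eta\in(0,1]$ be chosen later. A *$\pi$-coordinate* is a map
$$\omega(x)=\pi x-v((1-\pi)x),$$
where $v:\ker\pi\to\mathrm{ran}\,\pi$ is $\eta$-Lipschitz. Adding a constant to a $\pi$-coordinate gives another one. For an event $\mathcal E$, set
$$p(\mathcal E,t,\pi):=\sup_\omega\mathbb P\big(\mathcal E,\ \|\omega(m_t)\|\le\sigma\big).$$
Covering $\pi(\mathcal P)$ by balls of radius $\sigma$ shows that $\mathbb P(\mathcal E)\le C\sigma^{-u}p(\mathcal E,t,\pi)$.

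It therefore suffices to prove a one-block estimate. Let $\mathcal E\in\mathcal F_t$ imply $\|m_t-z\|\le c^T$. Let $\pi''$ be a projection of rank $u$ with $\|\pi''-\pi'\|\le c^T$. We claim that
$$p(\mathcal E,t+T,\pi'')\le C_1^{\,1+T1_{T>T_1}}\,|\det A|^{-1}\,p(\mathcal E,t,\pi).\tag{5.2}$$

*Step 1: pulling back a coordinate.* Let $\omega''$ be a $\pi''$-coordinate and put $\omega':=\pi'\omega''$. Then $\|\omega'\|\le2\|\omega''\|$, and
$$\|\omega'(x)-\omega'(\tilde x)-\pi'(x-\tilde x)\|\le2\eta\|(1-\pi')(x-\tilde x)\|+Cc^T\|x-\tilde x\|.\tag{5.3}$$
By (3.1) and Kirszbraun's theorem, the restriction of $f^T$ to $\mathcal P\cap B(z,c^T)$ extends to a map $\hat f$ on $H$ such that $\hat f-S$ is $(Cc)^T$-Lipschitz.

Put $\Xi(x):=A^{-1}\omega'(\hat f(x))-\pi x$. If $c\le\eta/C$ with $C$ large enough, (5.1) and (5.3) give
$$\|\Xi(x)-\Xi(\tilde x)\|\le\tfrac\eta2\|(1-\pi)(x-\tilde x)\|+\tfrac\eta4\|x-\tilde x\|.$$
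For each $e\in\ker\pi$, the contraction principle gives a unique $v(e)\in\mathrm{ran}\,\pi$ such that $v(e)+\Xi(v(e)+e)=0$. The same inequality shows that $v$ is $\eta$-Lipschitz.

Let $\omega$ be the associated $\pi$-coordinate. We have
$$A^{-1}\omega'(\hat f(x))-\omega(x)=\Xi(x)-\Xi(x-\omega(x)),$$
and this has norm at most $\frac\eta4\|\omega(x)\|$.

Write $w:=\omega(m_t)/\sigma$ and $m_{t+T}=f^T(m_t)+\sigma\zeta$. On $\mathcal E$, we obtain
$$\omega'(m_{t+T})/\sigma=A(w+R_1)+\pi'\zeta+R_2,\qquad\|R_1\|\le\tfrac\eta4\|w\|,\quad\|R_2\|\le C\eta\|\zeta\|.\tag{5.4}$$

*Step 2: summing over cells.* Divide the range of $\pi$ into cubes of diameter one. For each cube, the event $\mathcal E\cap\{w\in\text{cube}\}$ has probability at most $p(\mathcal E,t,\pi)$. We must therefore bound the sum, over all cubes, of the largest conditional probability of the event $\|\omega'(m_{t+T})\|\le2\sigma$.

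By (5.4), this event forces $\|w\|\le C^T(1+\|\zeta\|)$. By lemma 3.1(a), its conditional probability is at most $\min(1,C^T\|w\|^{-u-1})$. The sum is thus at most $C^T$. Since $|\det A|\le C^T$, this proves (5.2) when $T>T_1$.

Let $T\le T_1$. Choose $R$, depending on $T_1$, such that the cubes not contained in $B(0,R)$ contribute at most $|\det A|^{-1}$. For $\|w\|\le R$, (5.4) and lemma 3.1 bound the conditional probability by
$$\mathbb P(\|Aw+G\|\le4)+\delta.$$
Here $G$ is centered Gaussian with covariance $\pi'Q_T(z)\pi'^*$. The error $\delta$ can be made arbitrarily small by choosing $\eta$, then $c$, then $N_0$. We make its total contribution at most $|\det A|^{-1}$.

Let $\gamma_\Sigma$ be the centered Gaussian density with covariance $\Sigma$. Then
$$\mathbb P(\|Aw+G\|\le4)=\int_{A^{-1}B(0,4)}\gamma_\Sigma(x-w)\,dx.$$
Since $\Sigma\ge I/C_0$, this density is an average of translates of $\gamma_{I/C_0}$. Hence
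$$\sum_{\text{cubes}}\ \sup_{w\in\text{cube}}\gamma_\Sigma(x-w)\le C,$$
where $C$ depends only on $u$ and $C_0$. The main term is therefore at most $C|\det A|^{-1}$, and (5.2) follows. ∎

### 5.2 Proof of theorem 2.3

Fix $\eta>0$ and put $n:=\lfloor K\log N\rfloor$. We use the Oseledets projections $\pi(y)$ onto $E^u(y)$.

*Choice of blocks.* By lemma 3.2, there is a constant $C_0$ and a set of positive measure on which $\|\pi\|\le C_0$ and the last condition of (5.1) holds. Let $C_1$ be the associated constant.

By regularity, the first two conditions of (5.1) hold almost surely for all large $T$. We can thus choose an integer $T_0\ge\eta^{-1}\log C_1$ and a subset $\Gamma$ of positive measure on which they hold for all $T\ge T_0$.

For $y\in\Gamma$, let $T(y)$ be the time of the $T_0$-th return to $\Gamma$. It is integrable by Kac's lemma. Choose $T_1$ such that
$$\log C_1\int_\Gamma T\,1_{T>T_1}\,d\nu\le\eta,$$
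and let $c$ be given by proposition 5.1.

For a typical $y$, let $t_0$ be its first visit to $\Gamma$. Set $T_i:=T(y_{t_i})$ and $t_{i+1}:=t_i+T_i$, and stop at the last time $t_q\le n$. We have $q\le n/T_0$. The ergodic theorem gives
$$\max_iT_i=o(n),\qquad t_q=n-o(n),\qquad\log C_1\sum_{i<q}T_i1_{T_i>T_1}\le\eta n+o(n).$$
Moreover $\prod_i|\det A_i|=e^{\lambda^+n+o(n)}$.

By Egorov's theorem these estimates are uniform on a set $\mathcal Y$ with $\nu(\mathcal Y)\ge1-\eta$. For $y\in\mathcal Y$ and $N$ large, proposition 5.1 gives
$$\mathbb P\big(\|m_{t_i}-y_{t_i}\|\le c^{T_i}\text{ for all }i<q\big)\le N^{u/2}e^{-(\lambda^+-3\eta)n}.\tag{5.5}$$

*Counting orbits.* Since $\mathcal A$ has finite box dimension, each set $\Gamma\cap\{T=j\}$ can be divided into at most $C^j$ pieces of diameter at most $c^j/2$. Together with $\mathcal A\setminus\Gamma$, these pieces form a partition $\mathcal Q$. It has finite entropy because $T$ is integrable.

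By the Shannon–McMillan theorem, at most $e^{(h(\nu)+\eta)n}$ atoms of $\bigvee_{k<n}f^{-k}\mathcal Q$ suffice to cover a set of measure $1-o(1)$. Choose a representative $y\in\mathcal Y$ in each of these atoms that meets $\mathcal Y$.

If $Y$ lies in the atom of $y$, then $\|f^{t_i}(Y)-y_{t_i}\|\le c^{T_i}/2$ for $i<q$. Also $N^{-\beta}\le c^{T_i}/2$, since $T_i=o(\log N)$. On this atom, the event of theorem 2.3 therefore implies the event in (5.5).

Whatever the coupling, its probability is thus at most
$$\eta+o(1)+N^{u/2}e^{-(\lambda^+-h(\nu)-4\eta)n}.$$
The last term tends to zero when $\eta$ is small. Letting $\eta\to0$ ends the proof. ∎

**Remark 5.2.** Suppose $\lambda^+>0$ and $K>u/(2\lambda^+)$. The bound (5.5) does not use the assumption $h(\nu)<\lambda^+$. It shows that, for $\nu$-almost every $\mu$, the particles leave the $N^{-\beta}$-neighborhood of the orbit of $\mu$ before time $K\log N$, with probability tending to one. This is why $Y\ne\mu$ in (1.2).

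### 5.3 Proof of theorem 2.5

We prove (i). Let $\nu$ be a limit point, and work along the corresponding subsequence.

Fix $\delta>0$. By lemma 3.1(a) and the attractor property, there is an integer $k_0$ such that the following event $\mathcal E$ has probability tending to one:
$$\mathrm{dist}(m_k,\Lambda)\le\delta\quad\text{and}\quad\|m_{k+1}-f(m_k)\|\le\delta\qquad(k_0\le k\le n).$$
Since $\delta$ is arbitrary, $\nu$ is invariant and carried by $\Lambda$.

By compactness and lemma 3.2, there is a constant $C_0$ such that $(z,T,\pi_z,\pi_{f^T(z)})$ is a block for all $z\in\Lambda$ and all large $T$. Fix such a $T$ and apply proposition 5.1 with $T_1=T$. Set
$$\psi_T(z):=\log\big|\det Df^T(z)|_{E_z}\big|,$$
so that $\int\psi_T\,d\nu=T\int\psi_1\,d\nu$.

Take a finite partition $\mathcal Q$ of $\mathcal P$ into sets of diameter at most $\delta$ with $\nu$-null boundaries. For each atom $a$ within distance $\delta$ of $\Lambda$, choose $z_a\in\Lambda$ within distance $\delta$ of $a$. Let $a_k$ be the atom containing $m_k$, and consider the random word $\mathbf a=(a_0,\dots,a_{n-1})$.

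For a word that occurs on $\mathcal E$, we have $\|f^T(z_{a_k})-z_{a_{k+T}}\|\le C^T\delta$ for $k_0\le k<n-T$. If $\delta$ is small, proposition 5.1 therefore applies along every progression of step $T$ that starts in $[k_0,k_0+T)$.

Take logarithms and average over these $T$ progressions. The probability $P(\mathbf a)$ of such a word satisfies
$$-\log P(\mathbf a)\ge\frac1T\sum_{k_0\le k<n}\big(\psi_T(z_{a_k})-\log C_1\big)-\frac u2\log N-O(1).$$
For the other words, $-\log P(\mathbf a)\ge0$. Taking expectations and using $n\gg\log N$, we bound the Shannon entropy of $\mathbf a$:
$$\liminf_N\frac{\mathrm{Ent}(\mathbf a)}n\ge\int\psi_1\,d\nu-\frac{\log C_1}T-o_\delta(1).\tag{5.6}$$

On the other hand, fix $j\ge1$. Subadditivity and concavity of entropy give
$$\frac{\mathrm{Ent}(\mathbf a)}n\le\frac1j\,\mathrm{Ent}\Big(\frac1n\sum_{k<n}\mathrm{Law}(a_k,\dots,a_{k+j-1})\Big)+\frac{2j\log|\mathcal Q|}n.$$
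The averaged law converges to the law of the first $j$ symbols of a $\nu$-distributed orbit, because the boundaries are $\nu$-null. Letting $N\to\infty$ and then $j\to\infty$ shows that the left side of (5.6) is at most $h(\nu)$.

Finally let $\delta\to0$ and then $T\to\infty$. Since $C_1$ does not depend on $T$, we obtain (2.2).

Under the assumption of (ii), the appendix shows that
$$\nu_N(U)\longrightarrow1.\tag{5.7}$$
Assertion (ii) follows by applying (i) to the stationary chain, with $n=N$. ∎

## Appendix

### Proof of (5.7)

The compact set $f(\overline U)$ lies at a positive distance from $\mathcal P\setminus U$. By lemma 3.1(a), the probability of leaving $U$ in one step is at most $Ce^{-c_UN}$, for some $c_U>0$.

We next bound the probability of entering $U$. Fix $\mu\in\mathcal P$. By assumption, some iterate $f^j(\mu)$ is arbitrarily close to a point of the basin. Consider the two solutions issued from these points at time $j$. On $[j+1,j+2]$ they are uniformly positive and close in every $C^k$ norm.

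Pass from the first solution to the second by a smooth convex interpolation $\tilde\mu_t$. Its defect $R_t$ in the McKean–Vlasov equation is small and has zero mean. Hence $\tilde\mu_t$ solves the equation with the additional smooth drift
$$a_t:=-\tilde\mu_t^{-1}\nabla\Delta^{-1}R_t.$$
We can arrange that $\|a\|_\infty^2\le c_U/2$.

This controlled solution eventually enters $f(\overline U)$ and stays there. Lemma 3.1(a) applies to the drift $b+a$. So the controlled particles, started near $\mu$, are in $U$ at a suitable fixed time with probability at least $1/2$.

By Girsanov's theorem, their law has relative entropy at most $Nc_U/4$ with respect to the law of (1.1). The entropy inequality shows that the original particles are in $U$ at that time with probability at least $e^{-c_UN/2}/4$. By compactness of $\mathcal P$, one time $k$ works for all initial configurations.

In the stationary regime, the events $\{m_0\notin U,\ m_k\in U\}$ and $\{m_0\in U,\ m_k\notin U\}$ have the same probability. Therefore
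$$\tfrac14e^{-c_UN/2}\,\nu_N(\mathcal P\setminus U)\le Cke^{-c_UN},$$
which proves (5.7). ∎

### Proof of theorem 2.6

*Realization of a vector field.* On the circle with its normalized Lebesgue measure, set for $1\le i\le p$
$$\varphi_i(x):=\sqrt2\cos(ix),\qquad z_i(\mu):=\mu(\varphi_i),\qquad\mu_z:=1+\sum_iz_i\varphi_i.$$
Let $\mathsf D:=\mathrm{diag}(i^2/2)$. Given a smooth compactly supported vector field $R$ on $\mathbb R^p$, put $R^\alpha(z):=\alpha R(z/\alpha)$ and
$$b(x,\mu):=\frac1{\mu_z(x)}\sum_i\frac{R^\alpha_i(z)}{i^2}\,\varphi_i'(x),\qquad z=z(\mu).$$
For small $\alpha$ this drift is smooth and $\|b\|_\infty\le1/4$.

Write $\mu=\mu_z+\chi$, and let $\Pi$ be the $L^2$ projection onto the orthogonal complement of $1,\varphi_1,\dots,\varphi_p$. The McKean–Vlasov equation becomes
$$\dot z=-\mathsf Dz+R^\alpha(z)+\Big(\int\chi\,b\,\varphi_i'\Big)_{i\le p},\qquad\partial_t\chi=\tfrac12\chi''-\Pi(\chi b)'.$$
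Poincaré's inequality gives $\partial_t\|\chi\|_{L^2}^2\le-\frac12\|\chi\|_{L^2}^2$.

Thus the set $\{\chi=0\}$ is invariant and attracts all solutions at rate $1/4$. The same estimate holds for the linearized transverse equation. After rescaling by $\alpha$, the dynamics on this set is given by the vector field $-\mathsf Dz+R(z)$.

*Choice of the field.* Take a compact trapping region for $\Lambda_0$, with smooth boundary transverse to the given vector field. Inside this region, let $-\mathsf Dz+R(z)$ be a small positive multiple of that field.

Outside, glue it to the negative gradient of a Morse function with no local minimum, equal to $z\cdot\mathsf Dz/2$ plus a constant far away. Such a function exists by cancellation of the critical points of index zero [26].

The complement of the basin of $\Lambda_0$ is then a finite union of stable manifolds of positive codimension. So the basin is dense in $\mathbb R^p$.

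The set $\Lambda:=\{\mu_{\alpha z}:z\in\Lambda_0\}$ is an attractor in $\mathcal P$, since $\chi$ decays exponentially and the trapping region is robust. Every limit set lies in $\{\chi=0\}$, so the assumption of theorem 2.5(ii) holds.

Along $\Lambda$ the linearized flow is block triangular. We take the multiple so small that the inverse of its tangential block grows at rate at most $1/8$. The usual convergent series then gives a continuous invariant complement to the tangent space of $\{\chi=0\}$, contracted at rate $1/4$. Hence $\Lambda$ has a dominated splitting. Its bundle $E$ is the unstable bundle in the hyperbolic case and the center-unstable bundle in the Lorenz case.

*Identification of the limit.* In the hyperbolic case, the SRB measure is the only flow-invariant measure that satisfies (2.2), by the theorem of Bowen and Ruelle [27].

In the Lorenz case, the right side of (2.2) equals $\lambda^+$ for every ergodic measure other than the Dirac mass at the singularity. For that Dirac mass it is positive, while the entropy is zero.

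Ruelle's inequality and (2.2) therefore force almost every ergodic component of a limit point to be nonsingular and to satisfy Pesin's formula. Such a component is SRB by [6], and the SRB measure of a geometric Lorenz attractor is unique [28]. Theorem 2.5(ii) now gives (1.4). ∎
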